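\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\title{Scaling Limits for Internal Aggregation with Arbitrary Finite-State Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider growth models on $\Z^d$ in which every site runs the same finite-state random automaton, storing some of the particles it receives and passing the rest to its neighbors without bias. Internal DLA, the rotor-router model, the abelian sandpile and the Oslo model are examples. We prove that in dimensions two and three every such model, started from finitely many point sources in an absorbing cube, has a deterministic scaling limit. The limit solves a free boundary problem for a degenerate elliptic operator. The rank of a lattice attached to the automaton divides the models into two classes. If the rank is at least two, the operator is the Laplacian, and the limit shapes are the quadrature domains that Levine and Peres found for internal DLA. In particular, arbitrarily weak noise in the topplings makes the sandpile round. If the rank is one, the limit exists in every dimension $d\ge2$.
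\end{abstract}

\noindent{\bf Key words:} abelian network, abelian sandpile, homogenization, internal diffusion limited aggregation, obstacle problem, Oslo model, quadrature domain

\tableofcontents

\section{Introduction}

Diaconis and Fulton \cite{DF} grew a cluster in $\Z^d$ by letting each of several random walkers settle at the first vacant site it finds, and showed that the order of the walkers is irrelevant. The same is true whenever the total output of a site is determined by its total input; Bond and Levine \cite{BL} call such systems \emph{abelian networks}. Levine and Peres \cite{LP10} proved that internal DLA, the rotor-router model and the divisible sandpile have a common scaling limit. It is a ball for one point source and a quadrature domain for several. The abelian sandpile also has a scaling limit \cite{PS}, but a different one, which remembers the lattice. Does every local rule have a scaling limit? Which rules have the limit of internal DLA?

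To make these questions precise, let $E$ be the set of $2d$ unit vectors of $\Z^d$. Write $|y|$ for the $\ell^1$ norm of $y\in\R^E$, and $\one\in\R^E$ for the all-ones vector. A \emph{rule} consists of a finite set $S$ of states, a base state $o\in S$, a function $\chi:S\to\Z_{\ge0}$ giving the number of stored particles, and for each $s\in S$ a probability distribution on the pairs $(s',y)\in S\times\Z_{\ge0}^E$ that satisfy
\[ \chi(s')+|y|=\chi(s)+1. \]
A site stores the first $h=\chi(o)$ particles it receives, and is then in state $o$. At each later arrival it draws a pair $(s',y)$, independently of everything else given its state, moves to $s'$, and sends $y^e$ particles to its neighbor in direction $e$. We always assume that the chain on $S$ is irreducible, and that the rule is unbiased: the stationary mean of $y$ is $\one/2d$. We put $M=\max\chi$.

Internal DLA has one state, with $\chi=1$. The rotor-router model has $2d$ states, all with $\chi=1$. In the abelian sandpile, a site that reaches $2d$ particles \emph{topples}, sending one to each neighbor. In the Oslo model \cite{Oslo}, a site that reaches $2d$ particles topples with a fixed probability in $(0,1)$, and a site that reaches $2d+1$ always topples. Activated random walk and the stochastic sandpile (see \cite{LS}) are rules with two states.

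An \emph{excursion} is the run of the chain between successive visits to $o$. Let $Y\in\Z^E$ be its total output, and let $\Lambda\subset\Z^E$ be the group generated by the possible values of $Y$. Since $\EE Y$ is a positive multiple of $\one$, the real span of $\Lambda$ contains $\one$. Call the rule \emph{rigid} if $\Lambda$ has rank one, and \emph{diffusive} otherwise. A rule is rigid exactly when the numbers of particles sent in different directions stay within a bounded distance of each other. The rotor-router, abelian sandpile and Oslo rules are rigid. The other examples above are diffusive.

Fix a cube $\Omega=(-R,R)^d$ and a measure $\mu=\sum_{i=1}^k\lambda_i\delta_{x_i}$ with $x_i\in\Omega$ and $\lambda_i>0$. For large real $n$, deliver $\floor{\lambda_in^d}$ particles to the site $\floor{nx_i}$, for each $i$, and discard any particle that leaves $\Z^d\cap n\Omega$. The \emph{odometer} $u_n(x)$ is the total number of particles received by $x$. Let $\xi_n(x)$ be the number stored at $x$ in the end. Write $G_\Omega$ for the inverse of $-\frac1{2d}\sum_i\partial_i^2$ in $\Omega$ with zero boundary values. Our main results are the following two theorems.

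\begin{theorem}\label{main}
Fix any rule in dimension $2$ or $3$, or a rigid rule in any dimension $d\ge2$. There is a closed set $\Gamma$ of symmetric $d\times d$ matrices, depending only on the rule, such that $A\in\Gamma$ and $B\le A$ imply $B\in\Gamma$, and the following holds. For all $\Omega$ and $\mu$, the problem
\begin{equation}\label{fbp}
U=G_\Omega(\mu-\nu)\ge0,\qquad 0\le\nu\le M,\qquad D^2U\in\partial\Gamma\ \text{ a.e.\ on }\{U>0\}
\end{equation}
has a unique solution $(U,\nu)$. As $n\to\infty$, in probability,
\[ n^{-2}u_n(\floor{n\,\cdot})\to U\ \text{ locally uniformly in }\Omega\setminus\{x_1,\dots,x_k\},\qquad \xi_n(\floor{n\,\cdot})\to\nu\ \text{ weakly-}{*}. \]
\end{theorem}

\begin{theorem}\label{universal}
For every diffusive rule in dimension $2$ or $3$ there is a constant $\rho\in[0,M]$ such that
\[ \Gamma=\{A:\tr A\le2d\rho\},\qquad \nu=\rho\,1_{\{U>0\}}. \]
If $\rho>0$ and $R$ is large enough, then $\{U>0\}$ is the smash sum $B_1\oplus\dots\oplus B_k$ of \cite{LP10}, where $B_i$ is the ball of volume $\lambda_i/\rho$ centered at $x_i$.
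\end{theorem}

Thus a diffusive rule affects the limit only through the number $\rho$, and only a rigid rule can remember the lattice.

Call a rule \emph{retentive} if $\chi\ge1$, so that an occupied site never becomes vacant. For such rules we can remove the absorbing boundary and prove convergence of domains in the sense of \cite{LP10}. Write $D_\epsilon$ and $D^\epsilon$ for the inner and outer $\epsilon$-neighborhoods of a set $D$.

\begin{theorem}\label{domains}
Run a retentive rule as in Theorem~\ref{main} on all of $\Z^d$. If $R$ is large enough, then with probability tending to one no particle leaves $n\Omega$, so Theorem~\ref{main} applies. Let $A_n$ be the set of occupied sites and $D=\{U>0\}$. For every $\epsilon>0$,
\[ \PP\big(\Z^d\cap nD_\epsilon\subset A_n\subset nD^\epsilon\big)\to1. \]
\end{theorem}

For an example, take the sandpile in which a site that reaches $2d+1$ particles sheds $2d$ of them. This is the abelian sandpile on background height $-1$. Perturb it as follows: at each toppling, with probability $p$, the $2d$ particles choose their directions independently and uniformly. The perturbed rule is retentive and diffusive.

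\begin{corollary}
Let $d\in\{2,3\}$ and $p>0$. The perturbed sandpile grown from $N$ particles at the origin, rescaled by $N^{1/d}$, converges in probability to a Euclidean ball filled with constant density.
\end{corollary}

In contrast, the operator of the unperturbed planar sandpile is described by an Apollonian circle packing \cite{LPS}, and its limit shapes have flat boundary pieces \cite{Kal}.

The Oslo rule never emits more than the abelian sandpile rule, whose single-source cluster has radius $O(N^{1/d})$ \cite{LP09}. So the absorbing boundary plays no role for it either.

\begin{corollary}
The single-source Oslo model on $\Z^d$ has a deterministic scaling limit, in the sense of Theorem~\ref{main}, for every $d\ge2$.
\end{corollary}

Earlier results treat one rule at a time. For internal DLA and the rotor-router model \cite{LBG,LP09,LP10}, the final density on the cluster is $1$ by definition. Pegden and Smart \cite{PS} dealt with an unknown density for the abelian sandpile, and Bou-Rabee \cite{BR} extended their theorem to random initial heights. There, all randomness is fixed before the first toppling. For activated random walk, spherical growth and convergence to quadrature domains were conjectured by Levine and Silvestri \cite{LS}. The single-source problem on $\Z$ was solved by Hoffman, Johnson and Junge \cite{HJJ} and again by Forien \cite{For}, with methods particular to the line.

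The difficulty with a general rule is that a site has used about $n^2$ random instructions when the process stops. Its final state is decided by the last few, and which instructions come last is chosen by the process itself. So the environment seen by the odometer is biased, and no ergodic theorem applies directly. We show that at a suitable intermediate scale the bias is negligible. By the pigeonhole principle, the final configuration has little Fourier mass near some wavelength $\ell$. The odometer can then be described, to accuracy $o(\ell^2)$, with $o(1)$ bits per cube of side $\ell$. So few descriptions are possible that the law of large numbers holds for all of them at once.

Several ingredients are borrowed. The pigeonhole step is the energy increment argument familiar from regularity lemmas, and the counting is the entropy bound for ellipsoids \cite{KT}. For rigid rules we glue local supersolutions as in \cite{PS}, using Lipschitz percolation \cite{DDGHS} as it is used for pinned interfaces in \cite{DDS}. For diffusive rules we show that a cube nearly forgets what was poured into it. Levine and Liang \cite{LL} found an exact form of this property for activated random walk. Our proof of it requires $d\le3$, and diffusive rules in dimensions $d\ge4$ remain open.

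\section{Potential Theory Background}\label{background}

The three lemmas of this section are proved in Section~\ref{proofs}. Constants $c,C$ depend only on $d$ and the rule unless we say otherwise. A cube of side $\ell$ in $\Z^d$ is a translate of $\{1,\dots,\ell\}^d$. For such a cube $Q$, let $\partial Q$ be the set of outside sites adjacent to $Q$, let $\partial^-Q$ be the set of sites of $Q$ adjacent to $\partial Q$, and let $Q^\circ=Q\setminus\partial^-Q$.

\subsection{Least Action Principle}

Sample the chain of each site in advance. This gives independent \emph{stacks} $N_x$, where $N_x(k)\in\Z_{\ge0}^E$ is the total output of $x$ after $k$ arrivals. Let $\eta:V\to\Z_{\ge0}$ be an initial configuration on a cube $V$. A function $v$ with values in $\Z_{\ge0}$ is a \emph{supersolution} at $x$ if
\begin{equation}\label{super}
v(x)\ge\eta(x)+\sum_{e\in E}N^e_{x-e}\big(v(x-e)\big).
\end{equation}
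The right side is nondecreasing in $v$. Hence, as particles are processed one at a time, the counts never exceed a supersolution. The odometer $u$ is therefore the least function vanishing off $V$ that is a supersolution in $V$, and it satisfies (\ref{super}) with equality \cite{BL}. It is almost surely finite: $N_x(k)/k\to\one/2d$, so a large multiple of the function $g_V$ below, rounded to integers, is a supersolution.

Minimality shows that $u$ is nondecreasing in $\eta$. Let $Q\subset V$ be a cube. Pasting supersolutions along $\partial Q$ gives two more facts.
\begin{itemize}
\item The restriction $u|_Q$ is the odometer in $Q$ for the configuration $\eta$ plus the particles that enter $Q$ from outside.
\item If $v$ is a supersolution in $Q$ and $v\ge u$ on $\partial Q$, then $v\ge u$ in $Q$.
\end{itemize}

For a field $y:\Z^d\to\R^E$ and a function $f:\Z^d\to\R$, write
\[ \dv y(x)=\sum_{e}\big(y^e(x-e)-y^e(x)\big),\qquad \Delta f=\dv(f\one/2d). \]
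Thus $\Delta$ is the usual discrete Laplacian, with $\Delta|x|^2=1$. Fields defined on a cube are extended by zero. The final configuration is
\[ \xi=u-|N(u)|=\eta+\dv N(u)\in[0,M]. \]

\subsection{Discrete Potential Theory}

Let $V$ have side $L$, let $G=G_V$ be the inverse of $-\Delta$ with zero values outside $V$, and let $g_V=G_V1$. We use the standard estimates
\begin{equation}\label{green}
G(x,x)\le C\log L,\qquad |G(x,y)-G(x,y')|\le C(1+|x-y|)^{1-d}\quad(y\sim y'),
\end{equation}
\begin{equation}\label{torsion}
g_V\le dL^2,\qquad g_V\le CL\ \text{ on }\partial^-V,\qquad \langle g_V,1\rangle\ge cL^{d+2},\qquad 1\le G1_{\partial^-V}\le2d\ \text{ on }V,
\end{equation}
and, for any function $f$ and radius $s\ge1$,
\begin{equation}\label{interior}
|f(x)|\le Cs^2\max_{B(x,s)}|\Delta f|+C\Big(s^{-d}\sum_{B(x,s)}f^2\Big)^{1/2}.
\end{equation}
See \cite{LawLim}; estimates near the faces of a cube reduce to interior ones by odd reflection. Here $\langle f,f'\rangle=\sum_xf(x)f'(x)$.

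Our first lemma says that the odometer is close to the potential
\[ w=G(\eta-\xi). \]

\begin{lemma}\label{noise}
Let $\eta\ge0$ be any configuration on $V$, and put $H=G\eta+L^2$. If $L\ge C$, then with probability at least $1-\exp(-L^{0.001})$,
\[ |u-w|\le L^{0.01}H^{1/2}\quad\text{and}\quad\big|N(u)-u\one/2d\big|\le L^{0.01}H^{1/2}\qquad\text{on }V. \]
\end{lemma}

When these two inequalities hold we call the system \emph{regular}.

\subsection{Quiet Scales}

The eigenfunctions of $-\Delta$ on $V$ are products of sines $\phi_k$, indexed by $k\in\{1,\dots,L\}^d$. Their eigenvalues satisfy $\omega_k\ge c|k|^2/L^2$, where $|k|=\max_ik_i$. Normalize them for the norm $\|f\|^2=L^{-d}\sum_Vf^2$. Every $\xi:V\to[0,M]$ can be written as $\sum_k\hat\xi_k\phi_k$ with $\sum_k\hat\xi_k^2\le M^2$.

Given integers $\ell$ and $J$, put $K=L/\ell$. We say that $\ell$ is \emph{$J$-quiet} for $\xi$ if
\[ \sum_{K/J<|k|\le KJ}\hat\xi_k^{\,2}\le J^{-8}. \]
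In a sequence of scales whose successive ratios are at least $J^2$, these frequency bands are disjoint. So at most $M^2J^8$ of the scales fail to be quiet.

\begin{lemma}\label{coding}
Suppose $C\le J\le\min(\ell,K)$. There is a deterministic set $\mathcal Z$ of at most $\exp(K^d/J)$ functions $V\to[0,M]$ with the following property. If $\ell$ is $J$-quiet for $\xi:V\to[0,M]$, then there is $\zeta\in\mathcal Z$ such that, in any family of disjoint cubes $Q$ of side $\ell$ whose concentric triples lie in $V$, all but $CK^d/J$ cubes satisfy
\begin{equation}\label{accurate}
|G(\xi-\zeta)|\le\ell^2J^{-1/d}\quad\text{on }Q\cup\partial Q.
\end{equation}
\end{lemma}

We call $\zeta$ a \emph{code} for $\xi$, and we call a cube satisfying (\ref{accurate}) \emph{accurate}. The deterministic function
\[ w_\zeta=G(\eta-\zeta) \]
is the odometer predicted by the code.

\subsection{The Free Boundary Problem}

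In proving Theorems~\ref{main} and~\ref{universal} we may assume, by scaling, that $\Omega$ has side $1$. Then $V=\Z^d\cap n\Omega$ has side $L\sim n$. Every sequence of values of $n$ has a subsequence along which $\xi(\floor{n\,\cdot})$ converges in law, in the weak-$*$ topology, to a random $\nu:\Omega\to[0,M]$. By (\ref{green}), the rescaled potentials $L^{-2}G\xi$ are uniformly Lipschitz. They converge uniformly, jointly with $\xi$, to $G_\Omega\nu$. Away from the sources, $L^{-2}G\eta\to G_\Omega\mu$ locally uniformly. By Lemma~\ref{noise}, both $L^{-2}u$ and $L^{-2}w$ converge in law, locally uniformly away from the sources, to
\[ U=G_\Omega(\mu-\nu)\ge0. \]
We call $(U,\nu)$ a \emph{subsequential limit}.

Away from the sources, such a function $U$ lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$. Hence at almost every point it has a second order Taylor expansion, and $\tr D^2U=2d\nu$ there. Moreover $D^2U=0$ almost everywhere on $\{U=0\}$.

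\begin{lemma}\label{unique}
Let $\Gamma$ be closed, and suppose that $A\in\Gamma$ and $B\le A$ imply $B\in\Gamma$. Then (\ref{fbp}) has at most one solution.
\end{lemma}

It remains to find a set $\Gamma$ for which every subsequential limit solves (\ref{fbp}).

\section{Rigid Rules}

In this section the rule is rigid and $d\ge2$.

\begin{theorem}\label{rigid}
There is a set $\Gamma$ as in Lemma~\ref{unique}, depending only on the rule, such that every subsequential limit almost surely solves (\ref{fbp}).
\end{theorem}

\subsection{Local Supersolutions}

For $k\ge h$, let $s_x(k)$ be the state of $x$ after $k$ arrivals; we refer to $k$ as the \emph{height}. Two paths from $o$ to the same state have outputs that differ by a multiple of $\one$, as one sees by closing both with the same path back to $o$. Comparing the total outputs, we find a function $\psi:S\to\R^E$ with
\[ N_x(k)=\frac{k-h}{2d}\,\one+\psi(s_x(k)). \]
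So if $v\ge h$ and $\eta(x)=0$, condition (\ref{super}) reads
\begin{equation}\label{superrigid}
\Delta v(x)+\sum_e\psi^e\big(s_{x-e}(v(x-e))\big)\le h.
\end{equation}
Let $Q$ be a cube of side $\ell$ and $q$ a real function. Call $(Q,q)$ \emph{$\delta$-good} if there is $v:Q\to\Z$ with $|v-q|\le\delta\ell^2$ that satisfies (\ref{superrigid}) on $Q^\circ$. This event depends only on the states $s_x(k)$ with $x\in Q$ and $|k-q(x)|\le\delta\ell^2$.

Let $\pi$ be the period of the chain. Let $(\bar s_x(k))_{k\in\Z}$ be independent two-sided copies of the chain, stationary under $k\mapsto k+\pi$, with $\bar s_x(h)$ in the cyclic class of $o$. Given the states of $x$ up to height $k$, the law of its states from height $k+t$ onward is within $Ce^{-ct}$ of that of $\bar s_x$ in total variation. Write $\bar\PP$ for probabilities computed with the chains $\bar s_x$, and set
\[ p_\ell(A,\delta)=\bar\PP\Big(\big(\{1,\dots,\ell\}^d,\ \tfrac12x\cdot Ax\big)\text{ is $\delta$-good}\Big). \]
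This probability is unchanged if we translate the pair, or add an affine function with coefficients in $\pi\Z$. Every quadratic polynomial $q$ with Hessian $A$ is within $C\ell$, on $Q$, of one obtained in this way. Hence, for $\ell\ge C/\delta$,
\begin{equation}\label{tilt}
p_\ell(A,\delta/2)\le\bar\PP\big((Q,q)\text{ is $\delta$-good}\big)\le p_\ell(A,2\delta).
\end{equation}
Define
\[ \Gamma_0=\Big\{A:\ \limsup_{\ell\to\infty}p_\ell(A,\delta)=1\text{ for all }\delta>0\Big\},\qquad \Gamma=\overline{\{B:B\le A\text{ for some }A\in\Gamma_0\}}. \]

\subsection{Convergence of Odometers}

The first lemma shows that any Hessian the odometer uses must be available with probability close to one at a \emph{deterministic} height.

\begin{lemma}\label{inGamma}
For every subsequential limit, almost surely $D^2U\in\Gamma_0$ a.e.\ on $\{U>0\}$.
\end{lemma}

\begin{proof}
Fix $A\notin\Gamma_0$. There are $\delta,\theta>0$ with $p_\ell(A,\delta)\le1-\theta$ for all large $\ell$. We show that
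\[ F=\{x:U(x)>0,\ \|D^2U(x)-A\|_{\rm op}<\delta/(20d)\} \]
almost surely has measure zero. This suffices, since countably many such balls of matrices cover the complement of $\Gamma_0$. Suppose it fails.

Divide $\Omega$ into $K^d$ equal cubes. Call one of them \emph{flat} if its concentric double is at distance more than $\gamma$ from the sources and from $\partial\Omega$, and on this double $U>\gamma$ and $|U-q|<\delta/(8K^2)$ for some quadratic $q$ with Hessian $A$. Almost every $x\in F$ with $U(x)>2\gamma$, at distance more than $2\gamma$ from the sources and the boundary, lies in a flat cube for all large $K$. By Fatou's lemma we can choose $\gamma>0$ and $K_0$ so that, with probability more than $2\gamma$, there are at least $\gamma K^d$ flat cubes for every $K\ge K_0$.

Take $J$ large in terms of $\delta,\theta,\gamma$, and then increase $K_0$ as needed below. Put $K_j=K_0J^{3j}$ and $\ell_j=\floor{L/K_j}$ for $0\le j\le J^9$. For each $j$, tile $V$ from a corner by $K_j^d$ cubes of side $\ell_j$, ignoring the remainder. Flatness is an open condition on $U$. So for large $L$ in our subsequence, with probability at least $\gamma$ the system is regular and, for every $j$, at least $\gamma K_j^d$ tiles have the following properties. They are at distance at least $\gamma L/2$ from the sources and from $\partial V$; on them $w\ge\gamma L^2/2$; and on them $w$ is within $\delta\ell_j^2/6$ of a quadratic with Hessian $A$.

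Given $j$ and a code $\zeta$ at scale $\ell_j$, call a tile $Q$ \emph{eligible} if it satisfies the same distance condition, $w_\zeta\ge\gamma L^2/3$ on $Q$, and $|w_\zeta-q|\le\delta\ell_j^2/3$ on $Q$ for some quadratic $q$ with Hessian $A$. Fix one such quadratic $q_{\zeta,Q}$, and let $n_\zeta$ be the number of eligible tiles. These choices are deterministic.

On the event above, some $\ell_j$ is $J$-quiet for $\xi$. Let $\zeta$ be a code for $\xi$ at this scale. Each of the $\gamma K_j^d$ tiles is eligible if it is accurate, so $n_\zeta\ge\gamma K_j^d/2$. On a tile that is eligible and accurate, $|u-q_{\zeta,Q}|\le\delta\ell_j^2/2$. There the odometer itself shows that $(Q,q_{\zeta,Q})$ is $\delta/2$-good. Thus at least
\[ n_\zeta-CK_j^d/J\ge(1-\theta/4)\,n_\zeta \]
of the eligible tiles are $\delta/2$-good.

For fixed $j$ and $\zeta$, however, these events are independent. They involve only heights of order $L^2$, so by (\ref{tilt}) each has probability at most $1-\theta/2$ when $L$ is large. Hoeffding's inequality and a union bound over $j$ and $\zeta$ give
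\[ \gamma\le\sum_j\exp\Big(\frac{2K_j^d}{J}-\frac{\theta^2\gamma K_j^d}{16}\Big). \]
This is false if $J$ and then $K_0$ are large enough.
\end{proof}

The second lemma passes from one good scale $\ell$ to all large scales $L$.

\begin{lemma}\label{barrier}
Let $A\in\Gamma_0$ and $\epsilon>0$. Let $\varphi$ be a quadratic with Hessian $A-\epsilon I$, positive on a closed cube $B\subset\Omega$ containing no source. For every subsequential limit, almost surely, $U<\varphi$ on $\partial B$ implies $U\le\varphi$ in $B$.
\end{lemma}

\begin{proof}
Put $\varphi_L(x)=L^2\varphi(x/L)$. By the least action principle it suffices to construct, with probability tending to one, a supersolution $v=\varphi_L+O(\log L)$ on a neighborhood of $LB$.

Let $c_0=1/(1000d)$ and $\delta=c_0\epsilon/4$, and let $\theta>0$ be small in terms of $d$. Since $A\in\Gamma_0$, we can fix $\ell$ as large as we like with $p_\ell(A,\delta/2)\ge1-\theta$. Let $z$ range over the points of the grid $\floor{\ell/8d}\Z^d$ within $\ell^\infty$ distance $2\ell$ of $LB$, and let $Q_z$ be a cube of side $\ell$ centered as nearly as possible at $z$. For integers $j\ge0$ put
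\[ q_{z,j}(x)=\varphi_L(x)+\tfrac\epsilon2|x-z|^2+jc_0\epsilon\ell^2. \]
This quadratic has Hessian $A$. Call the cell $(z,j)$ \emph{open} if $(Q_z,q_{z,j})$ is $\delta$-good, and \emph{closed} otherwise.

For fixed $z$, different cells depend on ranges of heights separated by at least $c_0\epsilon\ell^2/2$. By (\ref{tilt}) and mixing, if $\ell$ and $L$ are large, each cell is closed with conditional probability at most $2\theta$ given the cells below it. The points $z$ can be split into $C_d$ classes so that the cubes within a class are disjoint. Hence any $t$ given cells are all closed with probability at most $(2\theta)^{t/C_d}$.

We now follow \cite{DDGHS}. Consider paths of cells that start at level $j=0$ and use two kinds of steps. An up step $(z,j)\to(z,j+1)$ is allowed if $(z,j)$ is closed. A down step $(z,j)\to(z',j-1)$ is allowed if $j\ge1$ and $z'$ is one of the at most $3^d-1$ grid points surrounding $z$. Let $j(z)$ be the highest level reachable at $z$. A self-avoiding path with $t$ up steps has length at most $2t$ and uses $t$ distinct closed cells. There are at most $C^t$ such sequences of steps from a given cell, with $C$ depending only on $d$. So if $\theta$ is small, $\max_zj(z)=O(\log L)$ with probability tending to one. By construction $(z,j(z))$ is open, and $j(\cdot)$ changes by at most $1$ between neighboring grid points.

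Let $v_z$ be a function witnessing that $(z,j(z))$ is open, and put
\[ v(x)=\min\{v_z(x):x\in Q_z\}. \]
Then $v=\varphi_L+O(\log L)$. Let $x$ be within distance $2$ of $LB$, and let $z'$ be the grid point nearest to $x$, so that $|x-z'|\le\ell/16$. If $x\in\partial^-Q_z$, then $|x-z|\ge\ell/3$ and $|j(z)-j(z')|\le10d$. Therefore
\[ v_z(x)-v_{z'}(x)\ge\Big(\frac\epsilon2\Big(\frac19-\frac1{256}\Big)-10dc_0\epsilon-2\delta\Big)\ell^2>0. \]
So the minimum at $x$ is attained by some $z$ with $x\in Q_z^\circ$. Since $v(x)=v_z(x)$ and $v\le v_z$ at the neighbors of $x$, the function $v$ satisfies (\ref{super}) at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Lemma~\ref{inGamma}, $D^2U\in\Gamma$ a.e.\ on $\{U>0\}$. Almost surely, Lemma~\ref{barrier} holds simultaneously for all $A$ in a countable dense subset of $\Gamma_0$ and all rational choices of $\epsilon$, $B$ and the affine part of $\varphi$.

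Let $x$ be a point, other than a source, at which $U(x)>0$ and $U$ has a second order expansion. Suppose $D^2U(x)$ is interior to $\Gamma$. Then $D^2U(x)<A-\epsilon I$ for some $A$ and $\epsilon$ in our countable family. So there are a small cube $B$ around $x$ and a quadratic $\varphi$ in the family with $\varphi>0$ on $B$, $\varphi>U$ on $\partial B$ and $\varphi(x)<U(x)$. This contradicts Lemma~\ref{barrier}.
\end{proof}

\section{Diffusive Rules}

In this section the rule is diffusive and $d\in\{2,3\}$.

\begin{theorem}\label{diffusive}
There is a constant $\rho\in[0,M]$, depending only on the rule, such that for every subsequential limit, almost surely $\nu=\rho$ a.e.\ on $\{U>0\}$.
\end{theorem}

For a cube $Q$ of side $\ell$, define the weighted density
\[ \Theta_Q(\xi)=\frac{\langle g_Q,\xi\rangle}{\langle g_Q,1\rangle}\in[0,M]. \]
The weight is chosen because $\sum_QG_Qf=\langle g_Q,f\rangle$. Thus a regular system in $Q$ with $G_Q\eta\le\ell^{3.9}$ satisfies
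\begin{equation}\label{totalodom}
\sum_Qu=\langle g_Q,\eta\rangle-\langle g_Q,1\rangle\big(\Theta_Q(\xi)+O(\ell^{-0.04})\big).
\end{equation}
The left side is nondecreasing in $\eta$. So for two such systems with the same stacks and $\eta\le\eta'$,
\begin{equation}\label{onesided}
\Theta_Q(\xi')\le\Theta_Q(\xi)+\frac{\langle g_Q,\eta'-\eta\rangle}{\langle g_Q,1\rangle}+O(\ell^{-0.04}).
\end{equation}

\subsection{Forgetting the Boundary Data}

We begin with the algebraic fact that separates diffusive rules from rigid ones. Write $\R\Lambda$ for the real span of $\Lambda$.

\begin{lemma}\label{rounding}
Let $Q$ be a cube, and let $f:Q\to\R\Lambda$ satisfy $\dv f=0$ on $Q^\circ$. Then there is $f':Q\to\Lambda$ with $|f-f'|\le C$ and $\dv f'=0$ on $Q^\circ$.
\end{lemma}

\begin{proof}
The real span of $\Lambda$ contains the rational vector $\one$, so $\Lambda$ has a basis $y_0,\dots,y_r$ in which $y_0$ is a multiple of $\one$. By hypothesis $r\ge1$. Define commuting difference operators with integer coefficients by $P_jb=\dv(b\,y_j)$. Then $P_0$ is a nonzero multiple of $\Delta$. Writing $f=\sum_jf_jy_j$, we have $\dv f=\sum_jP_jf_j$.

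Identify finitely supported real functions, and difference operators, with Laurent polynomials in $z_1,\dots,z_d$. We need two facts about $P_0$.

First, $P_0$ is irreducible. Up to a unit it equals $z_1^2+\alpha z_1+1$, where $\alpha=\sum_{i\ge2}(z_i+z_i^{-1})-2d$. A proper factorization would have the form $(z_1-a)(z_1-a^{-1})$ with $a$ a monomial. But $\alpha$ has at least three terms.

Second, if $x$ maximizes $x\cdot e$ over the support of $b$, then $P_0b(x+e)\ne0$. So the support of $P_0b$ extends one step beyond that of $b$ in every direction $e\in E$. In particular, if $P_0$ divided the adjoint $P_1^*$, the quotient would be constant, and $y_1$ would be a multiple of $y_0$. Thus $P_0$ does not divide $P_1^*$.

We claim that there are real functions $\Psi_1,\dots,\Psi_r$ on $\Z^d$ such that, on $Q^\circ\cup\partial Q^\circ$,
\begin{equation}\label{koszul}
f_0=-\sum_{j\ge1}P_j\Psi_j,\qquad f_j=P_0\Psi_j\quad(j\ge1).
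\end{equation}
This is a finite linear system. It is solvable provided $\sum_j\langle a_j,f_j\rangle=0$ for all $a_0,\dots,a_r$ supported in $Q^\circ\cup\partial Q^\circ$ with $P_0a_j=P_j^*a_0$ for every $j\ge1$. For such $a_j$, unique factorization gives $a_0=P_0b$ for some $b$, and then $a_j=P_j^*b$ for all $j$. By the second fact, $b$ is supported in $Q^\circ$. Hence $\sum_j\langle a_j,f_j\rangle=\langle b,\dv f\rangle=0$, which proves the claim.

Define $f'$ on $Q^\circ\cup\partial Q^\circ$ by (\ref{koszul}) with $\floor{\Psi_j}$ in place of $\Psi_j$. At the remaining sites of $Q$, let $f'$ be a point of $\Lambda$ nearest to $f$. Since the $P_j$ commute, $\dv f'=0$ on $Q^\circ$.
\end{proof}

Put $T=\floor{\ell^{3.5}}$. Let $m(\ell)$ be the mean of $\Theta_Q(\xi)$ when $Q$ has side $\ell$ and the initial configuration is $T1_{\partial^-Q}$.

\begin{lemma}\label{forget}
Let $\eta\ge0$ be supported on $\partial^-Q$, with $\ell^{3.6}\le G_Q\eta\le\ell^{3.9}$ on $Q$. Then the final configuration in $Q$ satisfies
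\[ |\EE\,\Theta_Q(\xi)-m(\ell)|\le C\ell^{-0.04}. \]
\end{lemma}

\begin{proof}
Write $G=G_Q$. In this proof an event is \emph{likely} if it fails with probability at most $\exp(-\ell^c)$. The output $Y$ of an excursion has exponential tails and mean $\tau\one/2d$, where $\tau\ge1$ is the mean length of an excursion. Fix an integer $t$ with $|t-T|\le\ell$.

\emph{Step 1: reading the stacks down to a small remainder.} We read whole excursions from the stacks in five rounds. In round $i$ we read $k_i(x)$ new excursions at $x\in Q$, where $k_i$ depends only on earlier rounds. Their total output is $k_i\EE Y+n_i$. Given the past, $n_i(x)\in\R\Lambda$ is a sum of independent centered vectors. Let
\[ (b_1,\dots,b_5)=(\ell^{2.1},\ \ell^{1.1},\ \ell^{0.6},\ \ell^{0.35},\ 0),\qquad \Phi=\tau^{-1}G(\eta-t1_{\partial^-Q}), \]
and set
\[ k_1=\floor{\Phi-b_1},\qquad k_{i+1}=\floor{b_i-b_{i+1}+\tau^{-1}G\dv n_i}\quad(1\le i\le4). \]
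By (\ref{green}), the coefficients $G(x,y+e)-G(x,y)$ in $G\dv n_i(x)$ are bounded, and their squares sum to at most $C\log\ell$. So if $\beta\ge0.3$ and $0\le k_i\le2\ell^\beta$, Bernstein's inequality shows that
\[ |n_i|+|G\dv n_i|\le\ell^{\beta/2+0.02}\quad\text{on }Q \]
is likely. Apply this in turn with $\beta=3.9,\ 2.1,\ 1.1,\ 0.6,\ 0.35$. It is likely that $0\le k_{i+1}\le2b_i$ for $1\le i\le4$, so that the procedure is well defined, and that $|n_5|\le\ell^{0.2}$. We work on this event.

Let $y:Q\to\Lambda$ be the total output read. We have
\[ \sum_{i\le5}k_i=\Phi+\tau^{-1}\sum_{i\le4}G\dv n_i-\vartheta,\qquad 0\le\vartheta\le5. \]
Since $\dv(k\,\EE Y)=\tau\Delta k$, the field $f=y-n_5+\vartheta\,\EE Y$ satisfies
\[ \dv f=t1_{\partial^-Q}-\eta\quad\text{on }Q. \]
Let $f'$ be given by Lemma~\ref{rounding}, and put $z=y-f'$ and $\eta'=\eta+\dv f'$ on $Q$. Then $z$ takes values in $\Lambda$, the function $\eta'$ is integer valued and supported on $\partial^-Q$, and
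\begin{equation}\label{cleaned}
\eta+\dv y=\eta'+\dv z,\qquad |z|\le C\ell^{0.2},\qquad |\eta'-t|\le C_1\ \text{ on }\partial^-Q.
\end{equation}
Here $C_1$ is an integer depending only on the rule. By (\ref{torsion}) we also have
\begin{equation}\label{floorbound}
|y|\le G\eta-t+C\ell^{2.1}.
\end{equation}

\emph{Step 2: hiding the remainder.} Condition on Step 1. At each site of $Q$, read an independent Poisson number of further excursions, with mean $T/(4\tau)$. Let $\Sigma$ be the field of their total outputs. We claim that
\begin{equation}\label{tv}
d_{TV}(\Sigma+z,\ \Sigma)\le C\Big(T^{-1}\sum_Q|z|^2\Big)^{1/2}\le C\ell^{-0.05}.
\end{equation}
The second inequality is where we use $d\le3$. For the first, choose finitely many possible values of $Y$ that generate $\Lambda$. The numbers of excursions with these outputs are independent Poisson variables with means of order $T$. Adding $z(x)$ to $\Sigma(x)$ amounts to shifting them by integers of size at most $C|z(x)|$. For the Poisson weights $p_j$ with mean $\lambda$,
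\[ \sum_{j\ge0}\big(\sqrt{p_j}-\sqrt{p_{j-1}}\big)^2\le\sum_{j\ge0}\frac{(p_j-p_{j-1})^2}{p_j}=\frac1\lambda. \]
So a shift by $j$ has squared Hellinger distance at most $j^2/\lambda$. Squared Hellinger distance is subadditive over products, and Hellinger distance bounds total variation. This proves (\ref{tv}).

\emph{Step 3: comparison.} We have now read the stacks up to height $a=h+|y|+|\Sigma|$. At this height every site is in state $o$, and the unread parts of the stacks are independent fresh copies. It is likely that $|\Sigma|\le T/3$. By Lemma~\ref{noise} it is likely that $u\ge G\eta-C\ell^2$. So by (\ref{floorbound}) it is likely that $u\ge a$. In that case $u-a$ is the least nonnegative supersolution for the unread stacks and the signed configuration
\[ \eta-h+\dv(y+\Sigma)=\eta'-h+\dv(\Sigma+z). \]
This configuration and the unread stacks therefore determine $\xi$.

Now run a second system in $Q$ from $\eta'$, with new stacks, and let $\xi'$ be its final configuration. Read its stacks as in Step 2, up to height $h+|\Sigma'|$. Since $G\eta'\ge t-C_1$, it is likely that its odometer exceeds this height. Then $\xi'$ is determined in the same way by $\eta'-h+\dv\Sigma'$ and fresh stacks. By (\ref{tv}),
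\[ |\EE\,\Theta_Q(\xi)-\EE\,\Theta_Q(\xi')|\le C\ell^{-0.05}. \]

Take $t=T+C_1$. By (\ref{cleaned}), $0\le\eta'-T1_{\partial^-Q}\le2C_11_{\partial^-Q}$, so (\ref{onesided}) gives $\EE\,\Theta_Q(\xi')\le m(\ell)+C\ell^{-0.04}$. Taking instead $t=T-C_1$ gives $m(\ell)\le\EE\,\Theta_Q(\xi')+C\ell^{-0.04}$. Since $\EE\,\Theta_Q(\xi)$ does not depend on $t$, the lemma follows.
\end{proof}

\subsection{Convergence of Densities}

For a cube $V$ of side $L$, put $J=J(L)=\floor{(\log L)^{1/10}}$.

\begin{prop}\label{density}
Fix $\gamma>0$. Let $\eta\ge0$ be a configuration on $V$. Let $W\subset V$ be a cube of side at least $\gamma L$, at distance at least $\gamma L$ from $\partial V$, on which $\eta=0$ and $G\eta\le L^2/\gamma$. With probability tending to one as $L\to\infty$, uniformly in $\eta$ and $W$, the following holds. If $w\ge\gamma L^2$ on $W$, then every $J$-quiet scale $\ell\in[L^{0.52},L^{0.55}]$ for $\xi$ satisfies
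\begin{equation}\label{densitybound}
\Big|\frac1{\#W}\sum_W\xi-m(\ell)\Big|\le C_\gamma J^{-1/3}.
\end{equation}
\end{prop}

\begin{proof}
Constants may depend on $\gamma$. Fix $\ell$ in the given range, and put $r=\ell^2J^{-1/d}$. Note that $L^{1.03}\le r\le L^{1.1}$ for large $L$. The cubes $Q$ of side $\ell$ with $Q\cup\partial Q\subset W$ split into $\ell^d$ families of disjoint cubes, according to their position modulo $\ell$. For a function $f$ on $\partial Q$ and $x\in Q$, write
\[ Bf(x)=\sum_{y\in\partial Q,\ y\sim x}f(y). \]
Then $G_QBf$ is the harmonic extension of $2df$.

Given a code $\zeta$, call $Q$ \emph{eligible} if $w_\zeta\ge\gamma L^2/2$ on $\partial Q$. For eligible $Q$, define the deterministic configurations
\[ \eta^\pm=B\floor{w_\zeta/2d\pm r}. \]
They satisfy the hypothesis of Lemma~\ref{forget}, because $\ell^{3.6}\le L^{1.98}$ and $\ell^{3.9}\ge L^{2.02}$. Let $u^\pm,\xi^\pm$ be their odometers and final configurations in $Q$, formed with the stacks of the system in $V$. Put $X_Q^\pm=\Theta_Q(\xi^\pm)$ if the corresponding system in $Q$ is regular. If it is not, put $X_Q^+=0$ or $X_Q^-=M$, respectively. For ineligible $Q$ put $X_Q^\pm=m(\ell)$.

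For a fixed code, sign and family, these variables are independent and lie in $[0,M]$. By Lemmas~\ref{noise} and~\ref{forget}, their means are $m(\ell)+O(\ell^{-0.04})$. By Hoeffding's inequality,
\begin{equation}\label{lln}
\Big|\sum_Q\big(X_Q^\pm-m(\ell)\big)\Big|\le CK^dJ^{-1/3}
\end{equation}
fails with probability at most $2\exp(-cK^dJ^{-2/3})$. There are at most $\exp(K^d/J)$ codes, and $K\ge L^{0.45}$. So with probability tending to one, (\ref{lln}) holds for all scales, codes, signs and families, and the system in $V$ is regular.

Work on this event. Suppose that $w\ge\gamma L^2$ on $W$ and that $\ell$ is quiet, and let $\zeta$ be a code for $\xi$. An accurate cube $Q$ is eligible. By regularity, the number of particles that enter $Q$ from $y\in\partial Q$ is $w(y)/2d+O(L^{1.01})$. This lies between the numbers $\floor{w_\zeta(y)/2d\pm r}$, so
\[ u^-\le u\le u^+\quad\text{on }Q. \]
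Since $\Delta w=\xi$ in $Q$,
\[ \sum_Qu=\langle g_Q,Bw/2d\rangle-\langle g_Q,1\rangle\,\Theta_Q(\xi)+O(\ell^dL^{1.01}). \]
The differences $\eta^\pm-Bw/2d$ are $O(r)$, and they are supported on $\partial^-Q$, where $g_Q\le C\ell$. Comparing with (\ref{totalodom}) for $u^\pm$, we obtain
\[ X_Q^+-CJ^{-1/3}\le\Theta_Q(\xi)\le X_Q^-+CJ^{-1/3}. \]
When one of the systems in $Q$ is not regular, the corresponding inequality is trivial.

Each family has at most $CK^d/J$ inaccurate cubes. So by (\ref{lln}), the average of $\Theta_Q(\xi)$ over all our cubes is $m(\ell)+O(J^{-1/3})$. In the sum $\sum_Q\Theta_Q(\xi)$, every site of $W$ at distance more than $\ell+1$ from $\partial W$ has total weight $1$. Hence this average differs from the density of $\xi$ in $W$ by $O(\ell/L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diffusive}]
For each large $L$, apply Proposition~\ref{density} with $\eta=(dM+1)L^21_{\partial^-V}$, with $W$ a central cube of side $\floor{L/2}$, and with a small fixed $\gamma$. By (\ref{torsion}), $w\ge L^2$ on $V$ for every outcome. So we may fix a deterministic function $\xi^L:V\to[0,M]$ that satisfies (\ref{densitybound}) at each of its quiet scales in the stated range. Let $\rho_L$ be its density in $W$.

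Let $L\le L'\le L^{1.01}$, so that $J(L')\le2J$, where $J=J(L)$. Consider the scales $\lceil L^{0.53}\rceil(2J)^{2j}$, $j\ge0$, that do not exceed $L^{0.55}$. They lie in the stated range for both $L$ and $L'$. There are at least $cJ^{10}/\log J$ of them, and at most $CJ^8$ fail to be quiet for $\xi^L$ or for $\xi^{L'}$. Applying (\ref{densitybound}) at a common quiet scale gives
\[ |\rho_L-\rho_{L'}|\le C(\log L)^{-1/30}. \]
These errors decrease geometrically along the sequence $L_{i+1}=\floor{L_i^{1.01}}$. Hence $\rho_L$ converges to a limit $\rho$.

Now consider the system with point sources. Fix $\gamma>0$ and a closed cube $B\subset\Omega$ containing no source, and let $W$ be a lattice cube approximating $LB$. Whatever its final configuration $\xi$ may be, $\xi$ and $\xi^L$ have a common quiet scale. So by Proposition~\ref{density}, with probability tending to one, $w\ge\gamma L^2$ on $W$ implies that the density of $\xi$ in $W$ is $\rho+o(1)$. In the limit, almost surely, $\nu$ has average $\rho$ on every rational cube $B$ on which $U>0$ and which contains no source. Therefore $\nu=\rho$ a.e.\ on $\{U>0\}$.
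\end{proof}

\section{Multiple Point Sources}

\subsection{Convergence of Odometers}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{universal}]
For a rigid rule take $\Gamma$ from Theorem~\ref{rigid}. For a diffusive rule take $\Gamma=\{A:\tr A\le2d\rho\}$, with $\rho$ from Theorem~\ref{diffusive}. In both cases every subsequential limit almost surely solves (\ref{fbp}). So a solution exists, and by Lemma~\ref{unique} it is unique. All subsequential limits equal this deterministic solution, which gives convergence in probability.

In the diffusive case, $\nu=\rho1_{\{U>0\}}$ because $D^2U=0$ a.e.\ on $\{U=0\}$. Suppose $\rho>0$. Let $U_i$ be the potential in $\R^d$ of $\lambda_i\delta_{x_i}-\rho1_{B_i}$, normalized like $G_\Omega$. By Newton's theorem it is positive in $B_i$ and vanishes elsewhere. Let $U_0$ be the continuum odometer of \cite{LP10} for the density $\sum_i1_{B_i}$. By \cite[Lemma~6.1]{LP10}, the smash sum of the balls is $\{U_0>0\}\cup\bigcup_iB_i$. This is the set where $\rho U_0+\sum_iU_i$ is positive, and the associated final density is $\rho$ on this set and zero off it. If $\Omega$ contains its closure, this function solves (\ref{fbp}) and therefore equals $U$.
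\end{proof}

\subsection{Convergence of Domains}

Write $Q(x,r)$ for the set of sites within $\ell^\infty$ distance $r$ of $x$. The next lemma excludes thin tentacles. The last step of its proof is the growth argument used for the rotor-router model in \cite[Section~4.2]{LP10}.

\begin{lemma}\label{tentacle}
For a retentive rule there is $\kappa>0$ such that, if $r$ is large, $Q(x,r)\subset V$ and $\eta=0$ on $Q(x,r)$, then
\[ \PP\Big(u(x)>0,\ \max_{Q(x,r)}u\le\kappa r^2\Big)\le\exp(-r^c). \]
\end{lemma}

\begin{proof}
Let $Q=Q(y,s)$ be a cube on which $\eta=0$, with $s$ an integer. We claim that, outside an event of probability $\exp(-s^c)$,
\begin{equation}\label{improve}
u\le s^2/(2d^2)\text{ on }\partial Q\quad\Longrightarrow\quad u(y)\le s^{1.02}.
\end{equation}
A site emits no more particles than it receives. So under the hypothesis of (\ref{improve}), $u$ is at most the odometer $u'$ in $Q$ for $\eta'=\floor{s^2/2d}1_{\partial^-Q}$. Suppose this system is regular, so that $|u'-w'|\le Cs^{1.01}$. The function $F=w'-|\cdot-y|^2$ is subharmonic on $Q^\circ\cap\{u'>0\}$, because $\Delta w'=\xi'\ge1$ there. By (\ref{torsion}), $F\le0$ on $\partial^-Q$. At sites where $u'=0$ we have $F\le Cs^{1.01}$. The maximum principle gives $w'(y)\le Cs^{1.01}$, which proves the claim.

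Take $\kappa=1/(20d^2)$. Applying (\ref{improve}) with $s=\floor{r/3}$ gives $u\le r^{1.02}$ on $Q(x,r/2)$. Applying it again with $s=\floor{r^{0.6}}$ gives $u\le r^{0.7}$ on $Q(x,r/4)$.

Let $n_j$ be the number of occupied sites in $Q(x,j)$. Each of them stores a particle, and these particles entered through occupied sites at distance $j+1$. So $n_j\le r^{0.7}(n_{j+1}-n_j)$ for $j+1\le r/4$. If $n_0=1$, then $n_{\floor{r/4}}\ge\exp(cr^{0.3})$, which exceeds the number of sites available. Hence $u(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{domains}]
Run the system in $n\Omega$ with $R$ large. At distance at least $Rn/4$ from the sources we have $G\eta\le C'n^2$, where $C'$ depends on $\mu$ but not on $R$. By Lemma~\ref{noise}, $u\le2C'n^2$ there with probability tending to one. Apply Lemma~\ref{tentacle} with $r=Rn/8$ at each site with $\|x\|_\infty=\floor{Rn/2}$. If $R$ is large enough, then with probability tending to one none of these sites is visited. So no particle leaves $n\Omega$.

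The closure of $D_\epsilon$ is a compact subset of $D$. So for some $\gamma>0$, with probability tending to one, $w\ge\gamma n^2$ on $nD_\epsilon$. Near a source this follows from the minimum principle for $G\eta$ and the bound $G\xi=O(n^2)$. Since $H\le w+O(n^2)$, Lemma~\ref{noise} gives $u>0$ on $nD_\epsilon$. As the rule is retentive, $A_n=\{u>0\}$, and the inner inclusion follows.

For the outer inclusion we may assume $\epsilon$ is small. Consider the sites $x\notin nD^\epsilon$ with $\|x\|_\infty\le Rn/2$, and put $r=\epsilon n/(2\sqrt d)$. The limit $U$ vanishes on the rescaled cubes $Q(x,r)$, so $u=o(n^2)$ uniformly on them. By Lemma~\ref{tentacle} and a union bound, with probability tending to one none of these sites is visited.
\end{proof}

\section{Potential Theory Proofs}\label{proofs}

\begin{proof}[Proof of Lemma~\ref{noise}]
The rule is unbiased, so solving Poisson's equation for the finite chain gives
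\[ N_y(k)-k\one/2d=\mathsf m_y(k)+O(1), \]
where $\mathsf m_y$ is a martingale with bounded increments. Process the particles one at a time, always at the first site, in a fixed ordering of $V$, where one is waiting. Let $u_t$ count the particles processed at each site by step $t$, and put $Z_t=N(u_t)-u_t\one/2d$. The numbers of stored and waiting particles are nonnegative, so
\[ -\Delta u_t\le\eta+\dv Z_t. \]
At the end, $-\Delta u=\eta-\xi+\dv Z$.

Fix $x\in V$ and let $f=G(x,\cdot)$. By (\ref{green}),
\[ G\dv Z_t(x)=\sum_{y,e}Z_t^e(y)\big(f(y+e)-f(y)\big)=\mathcal M_t(x)+O(L), \]
where $\mathcal M_t(x)$ is the same sum with $\mathsf m_y(u_t(y))$ in place of $Z_t(y)$. This is a martingale in $t$. A step at $y$ changes it by at most $C|\nabla f|(y)$, where
\[ |\nabla f|^2=\frac1{2d}\sum_e\big(f(\cdot+e)-f\big)^2=\Delta(f^2)-2f\Delta f. \]
Extend $H$ by $L^2$ outside $V$. It is superharmonic in $V$, and $f$ is supported in $V$. So summation by parts gives
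\[ \sum_yH|\nabla f|^2=\sum_yf^2\Delta H+2f(x)H(x)\le CH(x)\log L. \]

Stop the process if $u_t$ exceeds $2H$ at some site. Until then, the squares of our bounds on the increments of $\mathcal M(x)$ sum to at most $CH(x)\log L$. By the maximal form of Azuma's inequality, outside an event of probability $CL^d\exp(-cL^{0.02}/\log L)$,
\[ |\mathcal M_t(x)|\le\tfrac12L^{0.01}H(x)^{1/2} \]
for all $x$ and all $t$ up to the stopping time. When this holds, $u_t\le G\eta+L^{0.01}H^{1/2}\le2H$, so the process is never stopped. This proves the first bound. The second follows from Azuma's inequality for $\mathsf m_y(k)$, $k\le2H(y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{coding}]
If $\ell$ is quiet for $\xi$, then the high frequencies of $G\xi$ satisfy
\[ \sum_{|k|>K/J}\big(\hat\xi_k/\omega_k\big)^2\le CL^4\big(J^{-8}(J/K)^4+(KJ)^{-4}\big)\le C\ell^4J^{-4}. \]
There are at most $n=(K/J)^d$ remaining indices $k$. For each of them, let $z_k$ be the number
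\[ n^{1/2}J^2\ell^{-2}\,\hat\xi_k/\omega_k \]
rounded toward zero to an integer. For each vector $z$ that arises from a function for which $\ell$ is quiet, put one such function into $\mathcal Z$. If $\zeta$ is the one chosen for the vector of $\xi$, then
\begin{equation}\label{ltwo}
\|G(\xi-\zeta)\|\le C\ell^2J^{-2}.
\end{equation}

To count the vectors, let $t_k=J^{-4}(J|k|/K)^2\le1$. Then $t_k|z_k|\le Cn^{1/2}|\hat\xi_k|$, so $\sum_kt_k^2z_k^2\le Cn$. Therefore
\[ \#\mathcal Z\le e^{Cn}\prod_k\sum_{j\in\Z}e^{-t_k^2j^2}\le e^{Cn}\prod_k\frac3{t_k}\le\exp(Cn\log J), \]
where we used $\sum_{|k|\le K/J}\log\big(K/(J|k|)\big)\le Cn$. Since $d\ge2$, the right side is at most $\exp(K^d/J)$ for large $J$.

Put $f=G(\xi-\zeta)$, so that $|\Delta f|\le M$ in $V$. The triples $3Q$ have bounded overlap. So by (\ref{ltwo}), all but $CK^d/J$ of the cubes satisfy $\sum_{3Q}f^2\le\ell^{d+4}J^{-3}$. For such a cube, (\ref{interior}) with $s=\ell J^{-1/d}$ gives
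\[ |f|\le C\ell^2\big(J^{-2/d}+J^{-1}\big)\le\ell^2J^{-1/d}\quad\text{on }Q\cup\partial Q.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{unique}]
Let $(U,\nu)$ and $(U',\nu')$ be solutions. The function $f=G_\Omega(\nu'-\nu)$ equals $U-U'$ away from the sources. It is continuous on $\bar\Omega$, vanishes on $\partial\Omega$, and lies in $W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. Suppose $\max f>0$. For small $\epsilon>0$, the function $f+\epsilon|x|^2$ has an interior maximum at a point where $f>0$.

Bony's maximum principle \cite{Lions} states that at a local maximum of a $W^{2,p}$ function, $p\ge d$, the largest eigenvalue of the Hessian has essential lower limit at most zero. Hence
\[ U>U'\ge0\quad\text{and}\quad D^2U\le D^2U'-\epsilon I \]
on a set of positive measure. At almost every point of this set we reach a contradiction. If $U'=0$, then $D^2U'=0$, so $2d\nu=\tr D^2U<0$. If $U'>0$, then $D^2U'\in\Gamma$, so $D^2U$ is interior to $\Gamma$. Thus $f\le0$, and by symmetry $f=0$.
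\end{proof}

\section{Open Problems}

We expect Theorem~\ref{universal} to hold in every dimension. The only essential use of $d\le3$ is in (\ref{tv}). We hide a remainder at each of $\ell^d$ sites using $T$ excursions, and $T$ must stay below $\ell^4$ so that the noise $\sqrt T$ is small compared with $\ell^2$.

A second problem is to decide which rigid rules have a half-space for $\Gamma$. The rotor-router model does, and the planar abelian sandpile does not. We do not know the answer for the Oslo model.

Finally, our sites all start in the same state. Random initial states, as in \cite{BR}, can give a frozen environment that is the same at all heights. The percolation argument of Lemma~\ref{barrier} does not cover that case.

\end{document}
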